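\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\hy}[1]{|#1|_{\mathrm h}}

\title[Nonlinear Littlewood--Paley inequalities]{Littlewood--Paley--Rubio de Francia inequalities\\ for the nonlinear Fourier transform\\ and an $L^q$ Szeg\H{o} theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(a_I,b_I)$ be the $SU(1,1)$ nonlinear Fourier transform of the restriction of a sequence to an interval $I$. We prove that the sum of $\log|a_I|$ over an arbitrary family of disjoint intervals is controlled in $L^q$, $1\le q<\infty$, by the corresponding function $\log|a|$ of the whole sequence. For dyadic intervals the two are comparable. These are the nonlinear forms of the inequalities of Rubio de Francia and of Littlewood and Paley in $L^{2q}$. They need no smallness assumption, hold with $A_q$ weights when $q>1$, and have unweighted counterparts for Dirac operators.

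As a consequence, we characterize the Verblunsky coefficients of the measures on the unit circle whose density has logarithm in $L^q$. The case $q=1$ is Szeg\H{o}'s theorem.
\end{abstract}
\maketitle

\section{Introduction and main results}

By Szeg\H{o}'s theorem, the density of a measure on the unit circle has integrable logarithm exactly when the Verblunsky coefficients of the measure are square summable. This is the Plancherel theorem of nonlinear Fourier analysis. For ordinary Fourier series, the step from $L^2$ to $L^p$ is taken by Littlewood--Paley theory, in which dyadic blocks play the role of single coefficients. Tao and Thiele \cite{TT} proposed the general problem of finding which classical estimates survive for the nonlinear transform. This article settles that problem for the inequalities of Littlewood--Paley and Rubio de Francia in the range $2\le p<\infty$, and deduces the $L^q$ form of Szeg\H{o}'s theorem.

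Let $F=(F_n)_{n\ge0}$ be a sequence in the open unit disc $\D$. An \emph{interval} $I=[m,n)$ is a finite set $\{m,\dots,n-1\}$ of nonnegative integers, and $m,n$ are its \emph{endpoints}. The nonlinear Fourier transform of $F\mathbf 1_I$ is the product, ordered from left to right,
\begin{equation}\label{e:nlft}
\begin{pmatrix}a_I&b_I\\ \overline{b_I}&\overline{a_I}\end{pmatrix}(\zeta)
=\prod_{j=m}^{n-1}\frac1{\sqrt{1-|F_j|^2}}
\begin{pmatrix}1&F_j\zeta^j\\ \overline{F_j}\zeta^{-j}&1\end{pmatrix},\qquad \zeta\in\T.
\end{equation}
Let $f$ be the Schur function with Schur parameters $F$, see \S\ref{ss:schur}. The sizes of the transforms of $F\mathbf 1_I$ and of $F$ are measured on $\T$ by
\[
L_I=\log|a_I|^2=\log(1+|b_I|^2),\qquad L=-\log(1-|f|^2)\in[0,\infty].
\]
If $F$ is supported in $I$, then $L=L_I$. With normalized measure on $\T$, the nonlinear Plancherel identity \cite{Si,TT} reads
\begin{equation}\label{e:planch}
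\int_\T L=-\sum_{n\ge0}\log(1-|F_n|^2).
\end{equation}
The dyadic blocks are $\Delta_0=\{0\}$ and $\Delta_k=[2^{k-1},2^k)$, $k\ge1$.

\begin{theorem}\label{t:szego}
Let $\mu$ be a probability measure on $\T$ with infinite support and Verblunsky coefficients $F$, and let $w$ be the density of its absolutely continuous part. For $1\le q<\infty$,
\[
\log w\in L^q(\T)\quad\Longleftrightarrow\quad \sum_{k\ge0}L_{\Delta_k}\in L^q(\T).
\]
\end{theorem}

By \eqref{e:planch}, the right hand condition for $q=1$ is $F\in\ell^2$. In general, each summand is an explicit function of the coefficients in one dyadic block. Theorem \ref{t:szego} follows from the two norm inequalities below.

\subsection{Nonlinear square function estimates}
The first one allows arbitrary intervals.

\begin{theorem}\label{t:rdf}
Let $1<q<\infty$ and $v\in A_q$. For every sequence $F$ in $\D$ and every collection $\mathcal I$ of pairwise disjoint intervals,
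\[
\Big\|\sum_{I\in\mathcal I}L_I\Big\|_{L^q(v)}\le C\|L\|_{L^q(v)},
\]
where $C$ depends only on $q$ and $[v]_{A_q}$.
\end{theorem}

For dyadic blocks the inequality can be reversed.

\begin{theorem}\label{t:lp}
Let $1<q<\infty$ and $v\in A_q$. For every sequence $F$ in $\D$,
\[
C^{-1}\|L\|_{L^q(v)}\le\Big\|\sum_{k\ge0}L_{\Delta_k}\Big\|_{L^q(v)}\le C\|L\|_{L^q(v)},
\]
where $C$ depends only on $q$ and $[v]_{A_q}$.
\end{theorem}

When $q=1$ and $v=1$, both statements hold with $C=1$ by \eqref{e:planch}.

The constants do not depend on the size of $F$ or of its support, so the estimates pass to the Dirac equation. For $\varphi\in C_c(\R)$ and a bounded interval $I=[x_0,x_1)\subset\R$, let $a_I(\xi)$ be the upper left entry of $X(x_1)$, where
\[
X'(x)=X(x)\begin{pmatrix}0&\varphi(x)e^{i\xi x}\\ \overline{\varphi(x)}e^{-i\xi x}&0\end{pmatrix},\qquad X(x_0)=\mathrm{Id}.
\]
Write $a=a_I$ when $I$ contains the support of $\varphi$.

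\begin{corollary}\label{c:dirac}
Let $1\le q<\infty$. For every collection $\mathcal I$ of pairwise disjoint bounded intervals,
\[
\Big\|\sum_{I\in\mathcal I}\log|a_I|\Big\|_{L^q(\R)}\le C_q\big\|\log|a|\big\|_{L^q(\R)}.
\]
If $\operatorname{supp}\varphi\subset(0,\infty)$ and $\mathcal I=\{[2^{k-1},2^k):k\in\mathbb Z\}$, the two norms are comparable, with constants depending only on $q$.
\end{corollary}

\subsection{On the range of exponents}
Replacing $F$ by $\varepsilon F$ gives
\[
\varepsilon^{-2}L_I\to\Big|\sum_{n\in I}F_n\zeta^n\Big|^2,\qquad \varepsilon\to0.
\]
Thus Theorem \ref{t:rdf} contains Rubio de Francia's inequality \cite{RdF} on $L^p(v)$, with $p=2q$ and with his class of weights $A_{p/2}$. The same limit shows that the unweighted range $1\le q<\infty$ is optimal. For $q<1$, take singletons and $F=\varepsilon\mathbf 1_{[0,N)}$: the limiting left hand side is $N$ and the right hand side is $o(N)$. For $q=\infty$, use the unboundedness of Fourier partial sums on $L^\infty$. No weighted estimate is claimed at $q=1$, where the linear inequality for $A_1$ weights has been disproved \cite{Kr,SS}.

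The linear limit of Theorem \ref{t:lp} also holds for $\frac12<q<1$. We do not prove the nonlinear statement in that range.

\subsection{Earlier work on Szeg\H{o} theorems and nonlinear Fourier estimates}
Szeg\H{o}'s theorem has been extended in two main directions. Baxter's theorem and the strong Szeg\H{o} theorem place $\log w$ in the Wiener algebra and in $H^{1/2}$ respectively; see \cite{Si}. The higher order Szeg\H{o} theorems \cite{SZ,GZ,Lu} concern the integrability of $\log w$ against trigonometric polynomial weights. We know of no earlier description of the condition $\log w\in L^q$ for any $1<q<\infty$.

For the nonlinear transform, Christ and Kiselev \cite{CK} proved Hausdorff--Young and maximal inequalities, and a variational form is in \cite{OSTTW}. Suragan \cite{Su} recently obtained the Hausdorff--Young inequality with constant one. For the nonlinear Carleson problem see \cite{MTT,De,Po}. Those estimates concern data in $\ell^p$ or $L^p$ with $p\le2$. In Theorems \ref{t:rdf} and \ref{t:lp}, by contrast, both sides are norms of transforms. The classical proofs of such inequalities use duality and random signs, which require linearity. The multilinear expansions of \cite{CK} may diverge for square summable data, see \cite{TT}.

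Our proof uses three known ideas. The first is the entropy formula of Bessonov and Denisov \cite[Theorem 1]{BD}, which is the work closest to ours. It serves here as a substitute for local orthogonality. The second is the passage from local orthogonality to square function bounds through Carleson sequences subordinated to a function, in the form given by Di Plinio, Fl\'orez-Amatriain, Parissis and Roncal \cite{DFPR}. The third is that $\sqrt{\log\cosh}$ of the hyperbolic distance is a Hilbertian metric \cite{FH}. The main new step is Proposition \ref{p:g}. It bounds the hyperbolic $g$-function of $f$, an object studied by Kwon \cite{Kw}, pointwise in terms of lacunary blocks of Schur parameters.

\subsection{Notation and standard tools}\label{ss:tools}
The symbols $\lesssim$ and $\simeq$ hide absolute constants. When a weight is present, the constants may also depend on the exponent and, monotonically, on the Muckenhoupt characteristic. Write $P_z[h]$ for the Poisson integral of $h$ at $z\in\D$, put $P_rh(\zeta)=P_{r\zeta}[h]$, and let $M$ be the Hardy--Littlewood maximal operator on $\T$. For $h\ge0$ we have $P_rh\lesssim Mh$, together with Harnack's inequalities
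\begin{equation}\label{e:harnack}
\begin{aligned}
P_z[h]&\simeq P_{z'}[h]&&\text{if }|z-z'|\lesssim\min(1-|z|,1-|z'|),\\
P_{\rho\zeta}[h]&\le2\,\frac{1-\rho}{1-r}\,P_{r\zeta}[h]&&\text{if }0\le\rho\le r<1.
\end{aligned}
\end{equation}
We fix the radii $r_k=\exp(-2^{-k-1})$, $k\ge0$, so that $2^{-k-2}\le1-r_k\le2^{-k-1}$.

Two classical weighted results are needed. First, if $v\in A_2$ and $G$ is an $\ell^2$-valued function holomorphic near $\overline\D$, then
\begin{equation}\label{e:linear}
\int_\T\|G\|^2v\lesssim\int_\T\Big(\|G(0)\|^2+\int_0^1\|G'(\rho\zeta)\|^2(1-\rho)\,d\rho\Big)v(\zeta).
\end{equation}
For scalar $G$ this is the usual dual form of the boundedness of the $g$-function on $L^2(v^{-1})$, see \cite{MW,Ku}. The general case follows by summing over coordinates.

Second, we use Rubio de Francia's extrapolation theorem for pairs of functions \cite[Theorem 3.9]{CMP}, applied to $(\sqrt U,\sqrt V)$. For bounded $U,V\ge0$ it gives
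\begin{equation}\label{e:extra}
\int_\T Uv\lesssim\int_\T Vv\quad\forall v\in A_2
\qquad\Longrightarrow\qquad
\|U\|_{L^q(v)}\lesssim\|V\|_{L^q(v)}
\end{equation}
for all $1<q<\infty$ and $v\in A_{2q}$, and in particular for $v\in A_q$.

\subsection*{Structure of the paper}
Section \ref{s:local} contains the local orthogonality lemma and the resulting Carleson estimate. The hyperbolic $g$-function is treated in Section \ref{s:g}. Theorem \ref{t:rdf} is proved in Section \ref{s:rdf}, and the remaining statements in Section \ref{s:rest}.

\section{Local orthogonality in Schur's algorithm}\label{s:local}

\subsection{Two metrics on the disc}
For $x,y\in\D$ put
\[
u(x)=-\log(1-|x|^2),\qquad E(x)=\big(x^k/\sqrt k\big)_{k\ge1}\in\ell^2,\qquad D(x,y)=\|E(x)-E(y)\|.
\]
Since $\langle E(x),E(y)\rangle=-\log(1-x\bar y)$, we have
\[
D(x,y)^2=u\Big(\frac{x-y}{1-\bar yx}\Big).
\]
Hence $D$ is a metric invariant under the automorphisms of $\D$, and $D(0,x)^2=u(x)$. The definition of $E$ also gives $D(zx,zy)\le|z|D(x,y)$ for $|z|\le1$.

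Let $d$ be the hyperbolic distance with length element $|dx|/(1-|x|^2)$. From $2d(0,x)=u(x)+2\log(1+|x|)$ we get
\begin{equation}\label{e:ud}
u(x)\le2d(0,x)\le u(x)+2\sqrt{u(x)}.
\end{equation}
If $s:\D\to\D$ is holomorphic, then $u\circ s$ is subharmonic, and the hyperbolic derivative of $s$ is
\begin{equation}\label{e:hyp}
\hy{s'}:=\frac{|s'|}{1-|s|^2}=\|(E\circ s)'\|.
\end{equation}

\subsection{Transfer maps}\label{ss:schur}
For $|z|\le1$ and $I=[m,n)$ define self-maps of $\D$ by
\[
\tau_j(z)x=\frac{F_j+zx}{1+\overline{F_j}zx},\qquad T_I(z)=\tau_m(z)\circ\dots\circ\tau_{n-1}(z),
\]
and let $s_I(z)=T_I(z)0$. The Schur function with parameters $F_m,F_{m+1},\dots$ is the locally uniform limit $f_m=\lim_ns_{[m,n)}$, see \cite{Si}. Thus $f=f_0$ and $f_m(z)=T_I(z)f_n(z)$. For $\zeta\in\T$ the map $T_I(\zeta)$ is an automorphism of $\D$. In general
\begin{equation}\label{e:lip}
D(T_I(z)x,T_I(z)y)\le|z|^{|I|}D(x,y),\qquad d(T_I(z)x,T_I(z)y)\le d(x,y).
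\end{equation}

The map $\tau_j(z)$ has matrix $W_jZ$, where
\[
W_j=\frac1{\sqrt{1-|F_j|^2}}\begin{pmatrix}1&F_j\\ \overline{F_j}&1\end{pmatrix},\qquad Z=\begin{pmatrix}z&0\\0&1\end{pmatrix}.
\]
The product \eqref{e:nlft} equals $Z^m(W_mZ\cdots W_{n-1}Z)Z^{-n}$ at $z=\zeta$. Therefore $s_I=\zeta^{-m}b_I/\overline{a_I}$ on $\T$, and
\[
L_I(\zeta)=u(s_I(\zeta))=D(0,T_I(\zeta)0)^2.
\]
In particular $L_I$ depends only on the list $F_m,\dots,F_{n-1}$, and for adjacent intervals
\begin{equation}\label{e:triangle}
\sqrt{L_{I\cup J}}\le\sqrt{L_I}+\sqrt{L_J}.
\end{equation}

Finally, for $\zeta\in\T$,
\begin{equation}\label{e:reflect}
\overline{\tau_j(\zeta)^{-1}x}=\zeta\,\frac{\bar x-\overline{F_j}}{1-F_j\bar x}.
\end{equation}
This has two consequences. For fixed $x$, the function $\zeta\mapsto\overline{T_I(\zeta)^{-1}x}$ extends holomorphically to $\overline\D$, with values in $\D$. Also, since $D(0,T_I0)=D(0,T_I^{-1}0)$, the function $L_I$ does not change when the list $F_m,\dots,F_{n-1}$ is replaced by its \emph{reflection} $-\overline{F_{n-1}},\dots,-\overline{F_m}$.

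\subsection{Local orthogonality}
The identity \eqref{e:pyth} behind the next lemma is a form of \cite[Theorem 1]{BD}. We include a proof in terms of $D$.

\begin{lemma}\label{l:orth}
Suppose that $L\in L^1(\T)$, and let $z\in\D$. Then
\begin{equation}\label{e:ends}
(1-|z|^2)\sum_{j\ge0}u(f_j(z))\le P_z[L].
\end{equation}
Moreover, for every collection $\mathcal J$ of pairwise disjoint intervals,
\begin{equation}\label{e:bessel}
\sum_{J\in\mathcal J}P_z[L_J]\le3P_z[L]+3\sum_{[m,n)\in\mathcal J}\big(u(f_m(z))+u(f_n(z))\big).
\end{equation}
\end{lemma}

\begin{proof}
Almost everywhere on $\T$ we have $D(0,f_n)=D(s_{[0,n)},f)\le\sqrt{L_{[0,n)}}+\sqrt L$. Hence $E\circ f_n\in H^2(\ell^2)$, and we may define
\[
K_n=P_z\big[D(f_n,f_n(z))^2\big]=P_z[u(f_n)]-u(f_n(z))\ge0.
\]
Fix $J=[m,n)$ and let $t(\zeta)=T_J(\zeta)^{-1}f_m(z)$. By \eqref{e:reflect}, $\bar t$ is holomorphic. So
\[
\big\langle E\circ f_n-E(f_n(z)),\ E(f_n(z))-E\circ t\big\rangle
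\]
is the boundary value of an $H^1$ function vanishing at $z$, and its Poisson integral at $z$ is zero. By Pythagoras' theorem and the invariance of $D$,
\[
K_m=P_z\big[D(t,f_n)^2\big]=P_z\big[D(t,f_n(z))^2\big]+K_n,
\]
that is,
\begin{equation}\label{e:pyth}
K_m-K_n=P_z\big[D\big(f_m(z),T_J(\cdot)f_n(z)\big)^2\big].
\end{equation}
In particular $K_n$ is nonincreasing. The triangle inequality gives
\[
\sqrt{L_J(\zeta)}\le D(0,f_m(z))+D\big(f_m(z),T_J(\zeta)f_n(z)\big)+D(f_n(z),0).
\]
Square, integrate against the Poisson kernel, and sum over $\mathcal J$. The differences $K_m-K_n$ add up to at most $K_0\le P_z[L]$, which proves \eqref{e:bessel}.

For $J=\{n-1\}$ and $y=f_n(z)$, the identity \eqref{e:pyth} becomes
\[
K_{n-1}-K_n=P_z\big[D(zy,\zeta y)^2\big]=\sum_{k\ge1}(1-|z|^{2k})\frac{|y|^{2k}}k\ge(1-|z|^2)u(y).
\]
Summing over $n\ge1$ and using $K_0+u(f_0(z))=P_z[L]$ gives \eqref{e:ends}.
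\end{proof}

\subsection{A Carleson estimate}
The following is a version, with Poisson tails, of the bounds for subordinated Carleson sequences in \cite{DFPR}. The layer-cake argument is the one used there.

\begin{lemma}\label{l:carleson}
Let $H$ and $h_k$, $k\ge0$, be nonnegative integrable functions such that, for every $l\ge0$,
\[
\sum_{k\ge l}P_z[h_k]\le P_z[H]\qquad\text{whenever }|z|=r_l.
\]
Then $\|\sum_kP_{r_k}h_k\|_{L^q(v)}\lesssim\|H\|_{L^q(v)}$ for $1<q<\infty$ and $v\in A_q$.
\end{lemma}

\begin{proof}
To a dyadic arc $Q$ of measure $2^{-k}$ and center $\zeta_Q$ attach $z_Q=r_k\zeta_Q$ and $\lambda_Q=P_{z_Q}[h_k]$. By \eqref{e:harnack}, $P_{r_k}h_k\simeq\lambda_Q$ on $Q$. If $|Q|=2^{-l}$, then
\[
\begin{aligned}
\sum_{R\subseteq Q}\lambda_R|R|
&\lesssim\sum_{k\ge l}\int_QP_{r_k}h_k
\lesssim|Q|\sum_{k\ge l}P_{z_Q}[P_{r_k}h_k]
=|Q|\sum_{k\ge l}P_{r_kz_Q}[h_k]\\
&\lesssim|Q|\sum_{k\ge l}P_{z_Q}[h_k]\le|Q|P_{z_Q}[H]\lesssim\int_QMH.
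\end{aligned}
\]
Let $\psi\ge0$ have averages $\langle\psi\rangle_R$. Apply the last estimate to the maximal dyadic arcs on which the average exceeds $t$. These are disjoint and lie in $\{M\psi>t\}$, so
\[
\int_\T\psi\sum_kP_{r_k}h_k
\lesssim\int_0^\infty\sum_{\langle\psi\rangle_R>t}\lambda_R|R|\,dt
\lesssim\int_0^\infty\int_{\{M\psi>t\}}MH\,dt=\int_\T MH\,M\psi.
\]
The claim follows by duality, since $M$ is bounded on $L^q(v)$ and on $L^{q'}(v^{1-q'})$.
\end{proof}

\section{The hyperbolic $g$-function}\label{s:g}

Call a sequence of integers $(c_k)_{k\ge0}$ \emph{admissible} if $c_0=0$ and $2^{k-1}\le c_k<2^k$ for $k\ge1$.

\begin{proposition}\label{p:g}
Let $F$ be finitely supported, let $(c_k)$ be admissible, and put $J_k=[c_k,c_{k+1})$. For every $\zeta\in\T$,
\begin{equation}\label{e:g}
u(f(0))+\int_0^1\hy{f'}(\rho\zeta)^2(1-\rho)\,d\rho\lesssim\sum_{k\ge0}P_{r_k}L_{J_k}(\zeta).
\end{equation}
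Consequently, for every $v\in A_2$,
\begin{equation}\label{e:reverse}
\int_\T Lv\lesssim\sum_{k\ge0}\int_\T(P_{r_k}L_{J_k})\,v.
\end{equation}
\end{proposition}

The estimate \eqref{e:reverse} follows from \eqref{e:g}, \eqref{e:hyp} and \eqref{e:linear} with $G=E\circ f$. The difficulty in \eqref{e:g} is that a large block affects $f'$ at many finer scales, with exponentially large constants. We separate the scales into two classes. At the first, the exponential factors are absorbed by a geometric gain. At the second we use only the Schwarz--Pick lemma, and we count these scales by the maximal theorem on $\mathbb Z$.

\subsection{A Bernstein inequality}

\begin{lemma}\label{l:bern}
Let $|I|\le N$, $y\in\D$, $\zeta\in\T$, and $r=e^{-1/N}$. Put $s(z)=T_I(z)y$ and $B=P_{r\zeta}[u(s)]$. If $z\in\overline\D$ and $|z-\zeta|\le1/N$, then
\[
u(s(z))\lesssim B,\qquad \hy{s'}(z)\lesssim N\sqrt B\,e^{CB},
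\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
We first show that every polynomial $p$ of degree at most $N$ satisfies
\begin{equation}\label{e:poly}
\log|p(z)|\le C+CP_{r\zeta}[\log^+|p|],\qquad z\in\mathbb C,\quad|z-\zeta|\le2/N.
\end{equation}
For $|z|\le r$ this follows from subharmonicity and \eqref{e:harnack}. For $|z|>r$, use subharmonicity first for the polynomial $\xi\mapsto\xi^Np(r/\xi)$ at $\xi=r/z$, and then for $p$. This gives
\[
\log|p(z)|\le N\log(|z|/r)+P_{z^*}[\log^+|p|],\qquad z^*=r^2/\bar z.
\]
The first term is at most $3$. Since $|z^*|<r$ and $|z^*-z|\le6/N$, \eqref{e:harnack} applies to the second term, and \eqref{e:poly} follows.

Now write $I=[m,n)$ and
\[
\begin{pmatrix}\beta(z)\\ \alpha(z)\end{pmatrix}
=\frac1{\sqrt{1-|y|^2}}\,W_mZ\cdots W_{n-1}Z\begin{pmatrix}y\\1\end{pmatrix}.
\]
Then $\alpha,\beta$ are polynomials of degree at most $N$, and $s=\beta/\alpha$. The matrices $W_j$ preserve the form $|\alpha|^2-|\beta|^2$, and $Z$ does not decrease it when $|z|\le1$. So $|\alpha|^2-|\beta|^2\ge1$ on $\overline\D$, with equality on $\T$. Hence, on $\overline\D$,
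\begin{equation}\label{e:ab}
u(s)\le\log(1+|\beta|^2),\qquad \hy{s'}\le|\beta'\alpha-\beta\alpha'|,
\end{equation}
while $u(s)=\log(1+|\beta|^2)=\log|\alpha|^2$ on $\T$.

We may assume $B>0$. Let $\delta=\min(B,1)$. By concavity, $\log(1+|\beta|^2/\delta)\le u(s)/\delta$ on $\T$. Applying \eqref{e:poly} to $\alpha$ and to $\beta/\sqrt\delta$ therefore gives
\[
|\alpha(z)|\lesssim e^{CB},\qquad|\beta(z)|\lesssim\sqrt\delta\,e^{CB},\qquad |z-\zeta|\le2/N.
\]
Both claims follow from \eqref{e:ab}, the second one after Cauchy's estimates on discs of radius $1/N$.
\end{proof}

\subsection{Proof of Proposition \ref{p:g}}
Fix $\zeta$ and set
\[
s_k=s_{J_k},\qquad e_k=P_{r_k}L_{J_k}(\zeta),\qquad \sigma_l=\sum_{i\ge l}2^{l-i}\sqrt{e_i}.
\]
As $J_0=\{0\}$, we have $u(f(0))=e_0$. For $l\ge0$ let
\[
\gamma_l=\sup\big\{(1-\rho)\hy{f'}(\rho\zeta):2^{-l-1}<1-\rho\le2^{-l}\big\}.
\]
It suffices to prove that $\sum\gamma_l^2\lesssim\sum e_k$. Note that $\gamma_l\le1$ by the Schwarz--Pick lemma.

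Fix $l$ and $z=\rho\zeta$ with $2^{-l-1}<1-\rho\le2^{-l}$. Put $y_k=f_{c_k}(z)$ and $g_k=T_{J_k}(\cdot)y_{k+1}$. We differentiate
\[
f=T_{J_0}\circ\dots\circ T_{J_{l-1}}f_{c_l}
\]
at $z$, one occurrence of the variable at a time. The maps $T_{[0,c_k)}(z)$ do not expand the hyperbolic metric, so
\begin{equation}\label{e:chain}
\hy{f'}(z)\le\sum_{k<l}\hy{g_k'}(z)+\hy{f_{c_l}'}(z).
\end{equation}

\subsubsection*{Long blocks}
Let $|z'-z|\le2^{-l-2}$, so that $|z'|\le1-2^{-l-2}$. For $i\ge l$, subharmonicity and \eqref{e:harnack} give
\[
u(s_i(z'))\le P_{z'}[L_{J_i}]\lesssim P_z[L_{J_i}]\lesssim2^{i-l}e_i.
\]
For $i\ge l+2$ we have $c_i-c_l\ge2^{i-2}$, and hence $|z'|^{c_i-c_l}\le\exp(-2^{i-l-4})$. Repeated use of \eqref{e:lip} then yields
\[
D(0,f_{c_l}(z'))\le\sum_{i\ge l}|z'|^{c_i-c_l}D(0,s_i(z'))\lesssim\sigma_l.
\]
Taking $z'=z$, and also applying Cauchy's estimate to $E\circ f_{c_l}$, we obtain
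\begin{equation}\label{e:long}
D(0,y_l)\lesssim\sigma_l,\qquad 2^{-l}\hy{f_{c_l}'}(z)\lesssim\sigma_l.
\end{equation}

\subsubsection*{Short blocks}
Let $k<l$. Then $|J_k|\le2^{k+1}$ and $|z-\zeta|\le2^{-k-1}$, so Lemma \ref{l:bern} applies with $N=2^{k+1}$. It gives
\begin{equation}\label{e:short}
u(s_k(z))\lesssim e_k,\qquad 2^{-l}\hy{g_k'}(z)\lesssim2^{k-l}\sqrt{B_k}\,e^{CB_k},
\end{equation}
where, by the triangle inequality for $D$,
\[
B_k:=P_{r_k\zeta}[u(g_k)]\le2e_k+2u(y_{k+1}).
\]
We estimate $B_k$ in two ways. By \eqref{e:lip},
\[
D(0,y_{k+1})\le\sum_{k<i<l}D(0,s_i(z))+D(0,y_l),
\]
and the same inequality holds for $d$. Insert \eqref{e:long} and the first bound in \eqref{e:short}. The inequality for $D$ gives
\begin{equation}\label{e:B1}
\sqrt{B_k}\lesssim\sigma_l+\sum_{k\le i<l}\sqrt{e_i}.
\end{equation}
The inequality for $d$, combined with \eqref{e:ud}, gives
\begin{equation}\label{e:B2}
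B_k\lesssim\sigma_l+\sigma_l^2+\sum_{k\le i<l}\big(e_i+\sqrt{e_i}\big).
\end{equation}

\subsubsection*{Good and bad scales}
Let $0<\varepsilon<1$. Call $l$ \emph{good} if
\[
\sigma_l\le\varepsilon\qquad\text{and}\qquad\sum_{k\le i<l}e_i\le\varepsilon^2(l-k)\quad\text{for all }0\le k<l,
\]
and \emph{bad} otherwise. For good $l$, \eqref{e:B2} and the Cauchy--Schwarz inequality show that $B_k\lesssim\varepsilon(l-k)$. We fix $\varepsilon$ as an absolute constant so small that $e^{CB_k}\le2^{(l-k)/2}$ in \eqref{e:short}. Then \eqref{e:chain}--\eqref{e:B1} give, for good $l$,
\[
\gamma_l\lesssim\sigma_l+\sum_{k<l}2^{(k-l)/2}\Big(\sigma_l+\sum_{k\le i<l}\sqrt{e_i}\Big)\lesssim\sum_{i\ge0}2^{-|i-l|/2}\sqrt{e_i}.
\]
By Young's inequality, the sum of $\gamma_l^2$ over good $l$ is $\lesssim\sum e_i$.

Young's inequality also gives $\sum\sigma_l^2\le4\sum e_i$. So the first condition above fails for at most $4\varepsilon^{-2}\sum e_i$ values of $l$. By the weak type $(1,1)$ inequality for the maximal function on $\mathbb Z$, the second fails for $\lesssim\varepsilon^{-2}\sum e_i$ values of $l$. Since $\gamma_l\le1$, the bad scales contribute $\lesssim\sum e_i$ as well. This proves the proposition. \qed

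\section{Proof of Theorem \ref{t:rdf}}\label{s:rdf}

By monotone convergence we may assume that $\mathcal I$ is finite. We may also assume $L\in L^q(v)$, and then $L\in L^1(\T)$ by H\"older's inequality. We cut each interval into lacunary blocks at random points. Proposition \ref{p:g} holds for every choice of the points, and averaging over the choice controls the endpoint terms in \eqref{e:bessel}.

\subsection{A random Whitney decomposition}
Choose an admissible sequence at random, with $c_k$ uniformly distributed over the integers of $[2^{k-1},2^k)$. Partition each $I=[m,n)\in\mathcal I$ into \emph{blocks} $J$, each with a \emph{level} $k(J)$, as follows.

If $|I|\le3$, the blocks are the singletons, and they have level $0$. Otherwise let $\kappa\ge1$ be such that $2^{\kappa+1}\le|I|<2^{\kappa+2}$. The blocks are then
\[
[m+c_k,m+c_{k+1}),\qquad[n-c_{k+1},n-c_k),\qquad0\le k<\kappa,
\]
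of level $k$, and the central block $[m+c_\kappa,n-c_\kappa)$, of level $\kappa+1$. In all cases $|J|\le2^{k(J)+1}$.

We claim that, for every choice of $(c_k)$ and every $v\in A_2$,
\begin{equation}\label{e:whitney}
\int_\T L_Iv\lesssim\sum_{J\subset I}\int_\T(P_{r_{k(J)}}L_J)\,v,
\end{equation}
where the sum runs over the blocks of $I$. For $|I|\le3$ this follows from \eqref{e:triangle}, because $L_J$ is constant when $J$ is a singleton. For $|I|\ge4$, \eqref{e:triangle} gives
\[
L_I\le3\big(L_{[m,m+c_\kappa)}+L_{[m+c_\kappa,n-c_\kappa)}+L_{[n-c_\kappa,n)}\big).
\]
For the first term, apply \eqref{e:reverse} to the list $F_m,\dots,F_{m+c_\kappa-1}$, extended by zeros. For the third, apply it to the reflection of $F_{n-c_\kappa},\dots,F_{n-1}$, and recall that reflection changes none of the functions $L_J$. For the central block $J$, Lemma \ref{l:bern} with $y=0$, $z=\zeta$ and $N=2^{\kappa+2}$ gives $L_J\lesssim P_{r_{\kappa+1}}L_J$ pointwise. This proves \eqref{e:whitney}.

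Define
\[
h_k=\mathbb E\sum_{k(J)=k}L_J,
\]
where $J$ now runs over the blocks of all $I\in\mathcal I$. Sum \eqref{e:whitney} over $\mathcal I$, take expectations, and apply \eqref{e:extra}. We obtain
\begin{equation}\label{e:smooth}
\Big\|\sum_{I\in\mathcal I}L_I\Big\|_{L^q(v)}\lesssim\Big\|\sum_{k\ge0}P_{r_k}h_k\Big\|_{L^q(v)},\qquad v\in A_q.
\end{equation}

\subsection{The Carleson condition}
Fix $l\ge0$. For an integer $j$, let $\nu(j)$ be the number of blocks of level at least $l$ that have $j$ as an endpoint. We claim that
\begin{equation}\label{e:nu}
\mathbb E\,\nu(j)\le2^{3-l}.
\end{equation}
The blocks are disjoint, so $\nu(j)\le2$, which settles the case $l\le2$.

Let $l\ge3$. Every endpoint of a block of level at least $l$ has the form $m+c_i$ or $n-c_i$, for some $[m,n)\in\mathcal I$ and $l-1\le i\le\kappa$. Such a point is uniformly distributed over one of the windows
\[
m+[2^{i-1},2^i),\qquad n-[2^{i-1},2^i),
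\]
each of which has $2^{i-1}\ge2^{l-2}$ elements. These windows lie strictly between $m$ and $n$. Since $n-m\ge2^{\kappa+1}$, they are pairwise disjoint as $i$, the side and the interval vary. So $j$ lies in at most one window, and $\nu(j)\ne0$ with probability at most $2^{2-l}$. This proves \eqref{e:nu}.

Now let $|z|=r_l$, so that $2^{-l}\le2(1-|z|^2)$. Apply \eqref{e:bessel} to the blocks of level at least $l$ and take expectations. By \eqref{e:nu} and \eqref{e:ends},
\[
\sum_{k\ge l}P_z[h_k]\le3P_z[L]+3\cdot2^{3-l}\sum_{j\ge0}u(f_j(z))\le51\,P_z[L].
\]
Lemma \ref{l:carleson} with $H=51L$ bounds the right hand side of \eqref{e:smooth} by a constant times $\|L\|_{L^q(v)}$. The proof of Theorem \ref{t:rdf} is complete. \qed

\section{Proofs of Theorems \ref{t:lp}, \ref{t:szego} and Corollary \ref{c:dirac}}\label{s:rest}

\subsection{Proof of Theorem \ref{t:lp}}
The right hand inequality is a case of Theorem \ref{t:rdf}. For the left hand one, let $S=\sum_kL_{\Delta_k}$ and suppose first that $F$ is finitely supported. The admissible sequence $c_k=2^{k-1}$, $k\ge1$, has $J_k=\Delta_k$. So \eqref{e:reverse} and \eqref{e:extra} give
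\[
\|L\|_{L^q(v)}\lesssim\Big\|\sum_kP_{r_k}L_{\Delta_k}\Big\|_{L^q(v)}.
\]
For $\psi\ge0$ we have
\[
\int_\T\psi\sum_kP_{r_k}L_{\Delta_k}=\sum_k\int_\T L_{\Delta_k}P_{r_k}\psi\lesssim\int_\T S\,M\psi.
\]
By duality, $\|L\|_{L^q(v)}\lesssim\|S\|_{L^q(v)}$.

For general $F$, this shows that $\|L_{[0,2^n)}\|_{L^q(v)}\lesssim\|S\|_{L^q(v)}$ uniformly in $n$. For $r<1$,
\[
u(f(r\zeta))=\lim_nu\big(s_{[0,2^n)}(r\zeta)\big)\le\liminf_nP_rL_{[0,2^n)}(\zeta).
\]
The operators $P_r$ are uniformly bounded on $L^q(v)$. Two applications of Fatou's lemma, first in $n$ and then as $r\to1$, finish the proof. \qed

\subsection{Proof of Theorem \ref{t:szego}}
By Geronimus' theorem \cite{Si}, the Verblunsky coefficients of $\mu$ are the Schur parameters of the function $f$ defined by
\[
\frac{1+zf(z)}{1-zf(z)}=\int_\T\frac{\xi+z}{\xi-z}\,d\mu(\xi).
\]
Taking real parts and boundary values gives
\[
\log w=-L-2\log|1-\zeta f|\qquad\text{almost everywhere.}
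\]
The holomorphic function $\log(1-zf(z))$ vanishes at $0$ and has imaginary part bounded by $\pi/2$. By M.~Riesz's theorem, $\log|1-\zeta f|$ lies in $L^q$ for every finite $q$. Therefore $\log w\in L^q$ if and only if $L\in L^q$. For $q>1$ we conclude by Theorem \ref{t:lp}. For $q=1$, \eqref{e:planch} gives $\int L=\int\sum_kL_{\Delta_k}$. \qed

\subsection{Proof of Corollary \ref{c:dirac}}
Let $\eta=2^{-j}$ be small and put $F_n=\eta\varphi(n\eta)$. If $\varphi$ is not supported in $(0,\infty)$, shift the indices so that they are nonnegative; this changes no $L_J$. For a bounded interval $I\subset\R$ define
\[
L^\eta_I(\xi)=L_{\{n:\,n\eta\in I\}}(e^{i\eta\xi})\,\mathbf 1_{\{|\xi|\le\pi/\eta\}}.
\]
Up to errors $O(\eta^2)$ in each factor, \eqref{e:nlft} is the Euler scheme for $X$. Hence $L_I^\eta\to\log|a_I|^2$ pointwise as $\eta\to0$. By \eqref{e:ud} and \eqref{e:lip}, $L_I^\eta\le2\sum_nd(0,F_n)$, which is bounded uniformly in $\eta$. By \eqref{e:planch} and its continuous counterpart \cite{TT,DK},
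\[
\int_\R L_I^\eta\,d\xi\to2\pi\int_I|\varphi|^2\,dx=\int_\R\log|a_I|^2\,d\xi.
\]
Scheff\'e's lemma gives convergence in $L^1(\R)$, and the uniform bound gives it in $L^q(\R)$.

We may therefore pass to the limit in Theorem \ref{t:rdf} with $v=1$, or in \eqref{e:planch} if $q=1$. This proves the first claim for finite $\mathcal I$, and monotone convergence gives the general case. If $\operatorname{supp}\varphi\subset(0,\infty)$, only finitely many dyadic intervals meet the support, and for small $\eta$ these correspond to blocks $\Delta_k$. The second claim then follows in the same way from Theorem \ref{t:lp}. \qed

\end{document}
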